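\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newcommand{\ee}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\zz}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Co-existence of types for rock-paper-scissors on expanders and on graphs of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the rock-paper-scissors process on a graph, adjacent vertices meet at random and the loser adopts the type of the winner. We prove that on every bounded-degree expander of minimum degree at least three, with equal or nearly equal invasion rates, all three types keep positive proportions for a time exponential in the number of vertices. This covers random regular graphs of every fixed degree at least three, and rules out the absorbing phase predicted by Szolnoki and Szab\'o for degree six and above. We also prove co-existence on every transitive graph of exponential growth.
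\end{abstract}

\section{Introduction}

We study a population of three types, living on the vertices of a network, in which each type invades a second and is invaded by the third. Such cyclic dominance is one of the standard explanations for the persistence of diversity. Whether it really keeps all three types alive is a delicate question, because the mean-field equations are neutral: they preserve the product of the three proportions.

Haslegrave and Jordan \cite{HJ} answered this question for a growing network, in the preferential attachment framework of Antunovi\'c, Mossel and R\'acz \cite{AMR}. They showed that the product of the proportions is a supermartingale with a positive limit, so that the types cycle forever. In their model a vertex never changes its type, and the noise fades as the network grows. In a well-mixed population of fixed size the noise does not fade, and two of the types are soon lost. It has long been believed that restricting interactions to the edges of a sparse network can prevent this, but the evidence has come mainly from experiments, simulations and moment closures.

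In this paper we prove co-existence on every bounded-degree expander of minimum degree at least three, provided that the three invasion rates are equal or close to equal. Each type holds a positive proportion of the vertices for an exponentially long time. The degree need not be large, and nothing is assumed about the local structure of the graph. We also treat infinite graphs which are non-amenable, or transitive with exponential growth. There all three types survive with positive probability from any configuration containing them, and there is a stationary distribution in which all are present.

Both results come from one estimate, which holds without any assumption on expansion or growth. With equal rates, if the three types meet somewhere, then they later meet at any prescribed place at distance $d$ with probability $e^{-o(d)}$, whatever the rest of the configuration may be. Any exponential growth in the number of available places outweighs this loss. The estimate is valid on $\zz^2$, but it is too weak to give co-existence there. Our arguments also need bounded degrees, so they do not apply to the preferential attachment graph itself.

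\section{The Bramson--Griffeath framework}

Throughout, $G=(V,E)$ is a connected simple graph, finite or infinite, whose degrees lie between $3$ and $\Delta$. We assume that its diameter is at least $100$, which is automatic if it has enough vertices. We write $d$ for graph distance and $B(x,R)$ for the closed ball, so that $|B(x,R)|\le\Delta^{R+1}$. The letters $C$ and $c$ denote positive constants which depend only on $\Delta$ and may change from line to line. We put $v=8\Delta$.

The process $(\eta_t)$ is the three-type cyclic particle system of Bramson and Griffeath \cite{BG}, with general rates. Each vertex has a type in $\zz/3\zz$, and a vertex of type $a$ converts each neighbour of type $a-1$ at rate $\lambda_a\in(0,1]$. By \emph{equal rates} we mean $\lambda_0=\lambda_1=\lambda_2=1$.

To construct the process, let $\omega$ be a Poisson process of unit intensity on $E\times[0,\infty)$, and call its points \emph{games}. With equal rates, a game between types $a$ and $a-1$ leaves both players with type $a$, and a game between equal types does nothing. With general rates each game carries an independent uniform mark in $[0,1]$, and a win for type $a$ takes effect only if the mark is at most $\lambda_a$.

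A \emph{route} from $(x,s)$ to $(y,t)$ is a walk from $x$ to $y$, possibly of length zero, whose edges carry games at increasing times in $(s,t]$. If there is one, we write $(x,s)\to(y,t)$. Types are transmitted along routes: for $s\le t$ we have $\eta_t(y)=\eta_s(x)$ for some $x$ with $(x,s)\to(y,t)$.

In a time interval of length $t$, the expected number of routes with $n$ edges which start at a given vertex is at most $(\Delta t)^n/n!$. Hence
\begin{equation}\label{speed}
\pr(\text{one of these routes has at least $R$ edges})\le e^{-R}\qquad\text{if }R\ge vt,
\end{equation}
and the same holds for routes which end at a given vertex. Let $T(x,y)$ be the least $t$ with $(x,0)\to(y,t)$. Following a shortest path gives $\pr(T(x,y)>t)\le2^{d(x,y)}e^{-t/2}$, and so
\begin{equation}\label{cover}
\pr\bigl(T(x,y)\le vR\text{ and }T(y,x)\le vR\text{ for all }y\in B(x,R)\bigr)\ge1-2\Delta e^{-R}.
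\end{equation}
By the strong Markov property, $\rho(x,y)=\ee T(x,y)$ satisfies the triangle inequality. Moreover
\begin{equation}\label{rho}
\frac{d(x,y)}{2v}\le\rho(x,y)\le d(x,y),\qquad \Var T(x,y)\le\rho(x,y).
\end{equation}
The lower bound follows from \eqref{speed}. For the variance, note that $T(x,y)$ has the law of a first-passage time with independent unit exponential edge weights. Aldous \cite[Section 2]{aldous} proved that on a finite graph the variance of such a time is at most its mean, and the infinite case follows by exhaustion and dominated convergence.

We will often insert extra games. Let $U\subset E\times[0,\infty)$ be a deterministic set of finite measure $|U|$, and let $\xi$ be a Poisson process of unit intensity on $U$, independent of $\omega$. The law of $\omega\cup\xi$ has density $e^{-|U|}2^{\omega(U)}$ with respect to that of $\omega$, and this density has second moment $e^{|U|}$. By Cauchy--Schwarz, every event $\mathcal A$ satisfies
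\begin{equation}\label{sprinkle}
\pr(\omega\in\mathcal A)\ge e^{-|U|}\,\pr(\omega\cup\xi\in\mathcal A)^2.
\end{equation}

\section{Rock-paper-scissors on expanders}

On the complete graph this process is the Moran model studied by Itoh \cite{itoh}. Czyzowicz et al.\ \cite{CGKKSU} proved that absorption takes polynomial time there, whereas on a star with $n$ leaves it takes expected time $\exp(n^{\Omega(1)})$ from a nearly balanced start. On $\zz$, with equal rates and uniformly random initial types, every vertex changes type infinitely often \cite{BG}, but Foxall and Lyu \cite{FL} showed that the process clusters. Experiments with bacteria support co-existence in the plane \cite{kerr}, and proving it on $\zz^2$ is one of the problems in Durrett's survey \cite{durrett}.

For random regular graphs, Szolnoki and Szab\'o \cite{SS} simulated the process with equal rates. They found sustained oscillations for degrees $3$ and $4$. For degree $6$ they found an absorbing phase, in which the oscillations grow until one type takes over, and they expected the same for all larger degrees; see also the review \cite{SF}. We know of no earlier proof of co-existence on random regular graphs of any degree.

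\subsection{Long-term behaviour of the process}

A graph with $n$ vertices is an \emph{$\alpha$-expander} if every set $A$ of at most $n/2$ vertices has at least $\alpha|A|$ neighbours outside $A$. Call a vertex $x$ of $G$ \emph{mixed} if all three types are present in $B(x,12)$.

\begin{theorem}\label{main}
For every $\Delta\ge3$ and $\alpha>0$ there is $\kappa>0$ with the following property. Suppose that $G$ is finite and has a subgraph $H$ which is an $\alpha$-expander with $n\ge1/\kappa$ vertices, and that $\lambda_0,\lambda_1,\lambda_2\in[1-\kappa,1]$. If $s$ vertices of $H$ are mixed at time $0$, then with probability at least $1-e^{-\kappa s}$ each of the three types occupies at least $\kappa n$ vertices at every time $t\in[\kappa^{-1}\log n,\,e^{\kappa n}]$.
\end{theorem}

\begin{remark}
A random regular graph of fixed degree at least $3$ is an expander with high probability \cite{bollobas}, so the absorbing phase of \cite{SS} does not persist as $n\to\infty$. Our value of $\kappa$ is extremely small, and there is no conflict with simulations at accessible sizes. The proportion $\kappa$ does not depend on the initial configuration, and a single mixed vertex gives co-existence with probability bounded away from $0$.
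\end{remark}

We deduce Theorem \ref{main} from three propositions. The first is a crude bound, obtained by prescribing games one at a time. Say that a finite subtree of $G$, not necessarily induced, is \emph{stocked} if all three types occur among its leaves. A \emph{store} is a subtree with at most $12$ vertices and at least four leaves. Every vertex of a stocked store is mixed.

\begin{proposition}\label{crude}
Let the rates lie in $[1/2,1]$, let $t\ge1$, and let $S$ be a store containing $x$. If all three types are present in $B(x,3vt)$ at time $0$, then $S$ is stocked at time $t$ with probability at least $e^{-Ct}$. Every vertex lies in a store.
\end{proposition}

The second proposition is the heart of the argument. Call a sequence of vertices $y_0,\ldots,y_K$ an \emph{$r$-chain} if $\rho(y_{i-1},y_i)\le r$ for each $i$, and call it \emph{straight} if also $\rho(y_0,y_K)\ge(K-1)r$.

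\begin{proposition}\label{relay}
Let the rates be equal. For each $\eps\in(0,1)$ there are integers $K$ and $r_0$, depending only on $\eps$ and $\Delta$, such that the following holds. If $r\ge r_0$ is an integer, $y_0,\ldots,y_K$ is a straight $r$-chain, and $y_0$ is mixed at time $0$, then for some $i\in\{1,\ldots,K\}$
\[\pr\bigl(y_i\text{ is mixed at time }(1+\eps)ir\bigr)\ge e^{-C\eps ir}.\]
\end{proposition}

The third removes the assumption of straightness.

\begin{proposition}\label{subexp}
Let the rates be equal. For each $\eps>0$ there is $t_0$, depending only on $\eps$ and $\Delta$, such that the following holds whenever $t\ge t_0$ and $|V|\ge t_0$. If some vertex within distance $t/5$ of $x$ is mixed at time $0$, then $x$ is mixed at time $t$ with probability at least $e^{-\eps t}$.
\end{proposition}

For Proposition \ref{crude} we need to know what prescribed games can achieve inside a tree.

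\begin{lemma}\label{trees}
Let $S$ be a stocked tree. Each of the following can be done with a number of games bounded in terms of $|S|$.
\begin{enumerate}
\item[(a)] If $S$ has at least four leaves and $z\in S$, then games on edges of $S$ can give $z$ any chosen type, and leave all three types among the leaves other than $z$.
\item[(b)] If $S$ has at least four leaves and $z,z'\in S$, then games on edges of $S$ can ensure that $S$ will be stocked after a game between $z$ and $z'$.
\item[(c)] If $S'$ is obtained by attaching a new leaf to $S$, then games on edges of $S'$ can stock $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The interior of $S$, meaning the set of non-leaves, is connected. It can be made to have a single type: given a connected set of one type and an adjacent vertex of another, let the winning type spread over both, and repeat. If the interior has type $a$, a leaf of type $a+1$ can convert all of it. So the interior can be given any type without changing the leaves.

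Call a leaf \emph{spare} if the other leaves include all three types. The type of a spare leaf can be increased by $1$, by giving the interior the type which beats it and playing one more game. So a spare leaf can be given any type without changing the other leaves.

If there are at least four leaves and the leaf $z$ is not spare, then two of the other leaves share a type. Giving one of them the type of $z$ makes $z$ spare. This proves (a). In (b) there is nothing to do if both vertices are interior. Otherwise, say that $z$ is a leaf. Make it spare and, if $z'$ is also a leaf, give $z$ the type of $z'$.

For (c), let the new leaf $z$ be attached to $w$. Then $S'$ is already stocked unless $w$ is the only leaf of $S$ of some type $a$. If $z$ has type $a$ or $a-1$, play $wz$. If $z$ has type $a+1$, take a leaf of $S$ of type $a+1$ and increase its type twice, converting the interior first from a leaf of type $a+2$ and then from $w$.
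\end{proof}

\begin{proof}[Proof of Proposition \ref{crude}]
Given a vertex $z$, take a shortest path $z=u_0,\ldots,u_5$. The vertices $u_1$ and $u_4$ have neighbours off this path, and these are distinct since $d(u_1,u_4)=3$. Attaching them gives a store $S_z$ with $z\in S_z\subset B(z,5)$.

Divide $[0,t]$ into $\lceil13vt\rceil$ equal rounds. In each round we prescribe a bounded sequence of effective games, chosen according to the current configuration, and forbid all other games involving a bounded set of vertices. Each round succeeds with conditional probability at least $c$. It therefore suffices to stock $S$ in at most $13vt$ rounds, since any remaining rounds can leave $S$ undisturbed.

We first bring the three types together. There is a connected subset of $B(x,3vt)$ with at most $9vt+1$ vertices which contains them all. Pass to a minimal connected subset containing them all, and take a spanning tree of it. Each leaf has a type which occurs nowhere else in the tree. So the tree is a path $u_0,\ldots,u_l$ whose interior has a single type $a$, and we may suppose that $u_0$ has type $a+1$ and $u_l$ has type $a-1$. If $l\ge3$, play $u_0u_1$ and forbid other games at $u_0,u_1,u_2,u_l$. Then $u_1,\ldots,u_l$ contains all three types. After at most $9vt$ rounds of this kind we have a path $u,z,y$ in $B(x,3vt)$ whose types, after a cyclic relabelling, are $1,0,2$.

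In one more round we stock a star centred at $y$ or $z$. Let $y',y''$ be neighbours of $y$ other than $z$. Playing $uz$ and then $zy$ gives $z$ the types $1$ and $2$ in turn, and changes nothing else. So the star with leaves $z,y',y''$ can be stocked if $y'$ and $y''$ have different types. If both have type $1$, the game $yy'$ stocks it. If both have type $2$, the games $zy,yy',uz$ do. If both have type $0$, let $w$ be a third neighbour of $z$, and consider the star with leaves $u,y,w$. It is already stocked if $w$ has type $0$, and otherwise the games $uz,zy,zw,yy'$ stock it.

Finally, let $S'$ be a stocked tree with at most $12$ vertices, and let $S''$ be a store at bounded distance from it. We claim that one round can stock $S''$. If they are disjoint, join them by a shortest path to form a tree. Stock this tree by repeated use of Lemma \ref{trees}(c), and prune it down to $S''$ using Lemma \ref{trees}(a). This is possible because every tree containing $S''$ has at least four leaves. If $S'$ and $S''$ share a vertex, go by way of a store $S_z$ with $z$ at distance $50$ from that vertex. Following a shortest path to $x$, we thus stock $S$ in at most $3vt+3$ further rounds.
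\end{proof}

\subsection{Travelling along a straight chain}

Here we prove Proposition \ref{relay}, so the rates are equal. We begin with the idea. A single wave of one type travels at no cost. A second wave behind it may catch up, or may meet a pocket which the first wave has not yet cleared, and the resulting disturbance can destroy both. We send out $m$ waves at carefully spaced times, and insert games which speed each of them up on one step in every $k$. Since the chain is straight, the waves then outrun the disturbances they create. We choose $m$ so large that waves already present in the configuration cannot absorb all of ours, unless they bring the three types together themselves.

Fix $\eps$, and put
\[M=\lceil5v/\eps\rceil+1,\qquad m=2M^2+5,\qquad k=mM^2.\]
Set $b_m=0$, and for $j=m,\ldots,1$ define
\[w_j=9kv(b_j+1),\qquad b_{j-1}=2v^2w_j.\]
Both sequences decrease in $j$. Let $b=b_0$, $\ell=Mb$, $N=M^2b$ and $K=kN$. All these numbers depend only on $\eps$ and $\Delta$, and $r$ will be large compared with all of them.

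Given a straight $r$-chain, put $x_i=y_{ki}$ for $0\le i\le N$, and let $\tau=(k-\frac12)r$. For $i<i'$, straightness and the triangle inequality give $\rho(x_i,x_{i'})\ge((i'-i)k-1)r$. With \eqref{rho}, it follows that
\begin{equation}\label{dist}
(i'-i-1)\tau\le((i'-i)k-1)r\le d(x_i,x_{i'})\le4v(i'-i)\tau.
\end{equation}
The letter $q$ will range over $M-1,\ldots,M^2-1$. Put
\[I_q=[qb\tau,(q+1)b\tau],\qquad B_q=B(x_{qb},9vb\tau),\qquad B'_q=B(x_{qb},10v^2b\tau).\]
Let $\mathcal R_q$ be the event that all three types are present in $B'_q$ at time $qb\tau$. Our aim is to show that one of these events is not too unlikely.

We next define a moving store. Take a shortest path $x_0=u_0,\ldots,u_D=x_\ell$, where $D\le4v\ell\tau$. To each $u_i$ with $i<D$ and $i\equiv1\pmod3$, attach a neighbour off the path; these neighbours are distinct. The vertices $u_i,\ldots,u_{i+7}$, together with the two vertices attached to $u_{i+1},\ldots,u_{i+6}$, form a store. We can pass from each such store to the next by adding at most two leaves and then deleting at most two, and all the intermediate trees are stores.

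Divide $[0,(\ell+b)\tau]$ into \emph{slots} of length $1/(32v)$, and make one such addition or deletion at the end of each slot until the end of the path is reached. This gives a deterministic family of stores $S(t)$, for $0\le t\le(\ell+b)\tau$, with $x_0\in S(0)$. From time $\ell\tau/2$ onwards it equals a fixed store $S$ containing $x_\ell$.

Wave $j$ is scheduled to pass $x_i$ at time
\[t_{i,j}=(i-b_j)\tau\qquad(\ell\le i\le N,\ 1\le j\le m).\]
For each $i>\ell$ and each $j$, take a shortest path from $y_{ki-1}$ to $x_i$. It has at most $2vr$ edges. Divide $[t_{i,j}-r/4,t_{i,j}]$ into $2vr$ intervals of length $1/(8v)$, and call the product of the $l$th edge with the $l$th interval a \emph{cell}. Two cells either coincide or overlap in measure zero, and the number of cells is at most
\[2vr\,mN=2vrkb\le4vb\tau.\]
Let $U$ be the union of the cells, and let $\xi$ be a Poisson process of unit intensity on $U$, independent of $\omega$. Let $\mathcal H$ be the event that $\xi$ has a point in every cell. Then
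\begin{equation}\label{cells}
|U|\le Cb\tau,\qquad\pr(\mathcal H)\ge e^{-Cb\tau}.
\end{equation}
All cells occur after time $\ell\tau/2$ and, by \eqref{dist}, their edges do not meet $S$.

Write $\omega^*=\omega\cup\xi$. Let $F_j$ be the set of space-time points which can be reached by an $\omega^*$-route from $S\times\{t_{\ell,j}\}$, so that $F_1\supset\cdots\supset F_m$. Let $P$ be the set of points from which there is an $\omega^*$-route to $(x_N,N\tau)$.

Let $\mathcal G$ be the event that the routes of $\omega$ alone have the following properties, for all $0\le i,i'\le N$, all integers $1\le u\le N$, all $s\in\tau\zz\cap[0,N\tau]$ and all $q$.
\begin{enumerate}
\item[(G1)] Every $z\in B(x_i,u\tau)$ satisfies $(x_i,s)\to(z,s+vu\tau)$ and $(z,s)\to(x_i,s+vu\tau)$.
\item[(G2)] No route from $(x_i,s)$ leaves $B(x_i,vu\tau)$ by time $s+u\tau$.
\item[(G3)] If $i<i'$, then no route from $(x_i,s)$ reaches $x_{i'}$ in time less than $((i'-i)k-2)r$.
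\item[(G4)] If $i\ge1$, then $(x_{i-1},s)\to(y_{ki-1},s+\tau-r/4)$.
\item[(G5)] No route during $I_q$ goes from outside $B'_q$ to $B_q$.
\end{enumerate}
The number of conditions does not depend on $r$, and each holds with probability tending to $1$ as $r\to\infty$, uniformly in the graph and the chain. For (G1) and (G2) this follows from \eqref{cover} and \eqref{speed}. A failure of (G3) or (G4) requires a passage time of variance at most $Kr$ to differ from its mean by at least $r/4$, so Chebyshev's inequality applies. By \eqref{speed}, (G5) fails with probability at most $\Delta^{9vb\tau+1}e^{-9v^2b\tau}$. We may therefore assume that $\pr(\mathcal G)\ge9/10$.

\begin{lemma}\label{geometry}
On $\mathcal G\cap\mathcal H$ the following hold.
\begin{enumerate}
\item[(i)] We have $(x_N,N\tau)\in F_m$, but $(x_N,(N-b)\tau)\notin F_1$.
\item[(ii)] If $j\ge2$ and $(z,t)\in F_j\cap P$, then $(z',t)\in F_{j-1}$ for every neighbour $z'$ of $z$.
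\item[(iii)] If $(z,t)\in F_1\cap P$, then $t\in I_q$ for some $q$. For every such $q$, the ball $B_q$ contains $z$ and its neighbours.
\item[(iv)] The set $P$ does not meet $S\times\{(\ell+b)\tau\}$.
\item[(v)] Every $\omega^*$-route during $I_q$ which ends in $B_q$ starts in $B'_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $B(x_i,\tau)\times[t_{i,j}-\tau,t_{i,j}]$ the \emph{stop} $(i,j)$. Each game of $\xi$ takes place within a stop. The set $S\times\{t_{\ell,j}\}$ lies in the stop $(\ell,j)$, and $(x_N,N\tau)$ lies in the stop $(N,m)$.

Consider an $\omega$-route from the stop $(i,j)$ to the stop $(i',j')$. By (G1) it extends to an $\omega$-route from $(x_i,t_{i,j}-(v+1)\tau)$ to $(x_{i'},t_{i',j'}+v\tau)$. The extended route has duration $\sigma\tau$, where
\[\sigma=(i'-i)+\beta,\qquad\beta=b_j-b_{j'}+2v+1.\]
Since the original route runs forwards in time, $\sigma\ge2v$. If $i'>i$, then (G3) gives $(i'-i)k-2\le\sigma(k-\frac12)$, which rearranges to
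\begin{equation}\label{duration}
\sigma\le2k\beta+4.
\end{equation}
If $i'\le i$, then $0<\sigma\le\beta$, and \eqref{duration} holds again. As $\sigma>4$, we must have $\beta>0$. Hence $b_{j'}<b_j+2v+1\le b_{j-1}$, and so $j'\ge j$. Also \eqref{duration} gives $\sigma\le2k(b_j+2v+1)+4\le w_j$. By (G2), every point $(z,t)$ of the original route therefore satisfies
\begin{equation}\label{tube}
d(z,x_i)\le vw_j\tau,\qquad|t-i\tau|\le w_j\tau.
\end{equation}

A point of $F_j\cap P$ lies on an $\omega^*$-route from the stop $(\ell,j)$ to the stop $(N,m)$. Cut this route at the games of $\xi$ which it uses. The pieces are $\omega$-routes between stops, and we have just seen that the second indices of these stops never decrease. Since $w_j$ decreases in $j$, \emph{every $(z,t)\in F_j\cap P$ satisfies \eqref{tube} for some $i$ with $\ell\le i\le N$.}

By (G4), $\mathcal H$ and induction on $i$, we have $(x_i,t_{i,j})\in F_j$ for all $i$ and $j$. In particular $(x_N,N\tau)\in F_m$. If $(x_N,t)\in F_1$ with $t\le N\tau$, then this point is in $P$, and \eqref{dist} and \eqref{tube} give $N-i\le vw_1+1$. Thus $t\ge(N-vw_1-1-w_1)\tau>(N-b)\tau$, proving (i). In the same way, if $z\in S$ and $(z,t)\in F_1\cap P$, then $i\le\ell+vw_1+2$, and so $t<(\ell+b)\tau$. As $S\times\{(\ell+b)\tau\}\subset F_1$, this proves (iv).

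For (ii), take $i$ as in \eqref{tube}, and apply (G1) at the point $(x_i,t_{i,j-1})\in F_{j-1}$ with $u=vw_j+1$. Every neighbour of $z$ belongs to $F_{j-1}$ by the time
\[\bigl(i-b_{j-1}+v(vw_j+1)\bigr)\tau\le(i-w_j)\tau\le t.\]

In (iii) we have $(\ell-b)\tau\le t\le N\tau$, so $t$ lies in some $I_q$. For any such $q$, \eqref{tube} gives $|i-qb|\le2b$. Hence $d(z,x_{qb})+1\le8vb\tau+vw_1\tau+1\le9vb\tau$. The same calculation shows that every game of $\xi$ during $I_q$ has both players in $B_q$. So (v) follows by applying (G5) to the part of the route before it first uses $\xi$.
\end{proof}

We now turn to the types. Where only two types are present, they can be lifted to integer heights in such a way that a game replaces both heights by their maximum. A lifting of this kind was used for the three-colour cyclic cellular automaton by Gravner, Lyu and Sivakoff \cite{GLS}.

\begin{lemma}\label{dichotomy}
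If $S(0)$ is stocked at time $0$ and $r$ is sufficiently large, then $\pr(\mathcal R_q)\ge\exp(-Cqb\tau/M)$ for some $q$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the process driven by $\omega^*$ from the given initial configuration. Suppose first that, conditionally on $\mathcal H$, it satisfies at least one of the events $\mathcal R_q$ with probability at least $1/2$. Then some fixed $\mathcal R_q$ has conditional probability at least $1/(2M^2)$. By \eqref{sprinkle} and \eqref{cells}, the original process has $\pr(\mathcal R_q)\ge e^{-Cb\tau}$ for large $r$. This suffices, since $q\ge M-1$.

Otherwise, conditionally on $\mathcal H$, there is probability at least $2/5$ that $\mathcal G$ holds and $\zeta$ satisfies none of the $\mathcal R_q$. Fix $\omega^*$ in this event. We may assume that its games occur at distinct times, none of which is the end of a slot or a multiple of $\tau$, and that $P$ involves only finitely many games. We will describe an evolution of types on $P$ which we would like to see, and then insert further games to produce it.

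By Lemma \ref{geometry}(v), $\zeta$ uses at most two types on $B_q\times I_q$. Choose integers $h_q$ such that these types are among the residues of $h_q$ and $h_q+1$. We can do this with $M^2\le h_{M-1}\le M^2+2$ and $|h_{q+1}-h_q|\le1$. For $(z,t)\in B_q\times I_q$, let $h(z,t)$ be the member of $\{h_q,h_q+1\}$ which is congruent to $\zeta_t(z)$. The definitions for $q$ and $q+1$ agree where both apply, because the two pairs lie within three consecutive integers. Moreover
\[0\le h\le2M^2+3=m-2.\]
Let $g(z,t)$ be the largest $j$ with $(z,t)\in F_j$, or $0$ if there is none. For $(z,t)\in P$ define
\[\chi(z,t)=\begin{cases}\max\{h(z,t),g(z,t)\}\bmod3&\text{if }(z,t)\in F_1,\\ \zeta_t(z)&\text{otherwise.}\end{cases}\]
This makes sense by Lemma \ref{geometry}(iii). Since $h\ge0$, the first formula is valid at every point of $P$ at which $h$ is defined.

We claim that $\chi$ obeys the rules of the game. Consider a game of $\omega^*$ on $zz'$ at time $t$, with $(z,t)\in P$. Both players belong to $P$ before time $t$. If neither belongs to $F_1$ just before time $t$, then $\chi$ agrees with $\zeta$ before and after the game. Otherwise $h$ is defined for both players, by Lemma \ref{geometry}(iii). Their values of $h$ differ by at most $1$, and by Lemma \ref{geometry}(ii) so do their values of $g$. Hence so do their values of $\max\{h,g\}$. The game replaces each of $h$, $g$ and $\max\{h,g\}$ by the larger of its two values. Thus $\chi(z,t)$ is the winner of $\chi(z,t-)$ and $\chi(z',t-)$, as claimed. Between games $\chi(z,\cdot)$ is constant, except possibly for $z\in S$ at the times $t_{\ell,j}$.

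Let $U'$ be the set of pairs $(e,t)$ such that $e$ is an edge of $S(t)$. It is disjoint from $U$, and $|U'|\le C\ell\tau$. Let $\xi'$ be an independent Poisson process of unit intensity on $U'$, and let $\eta'$ be the process driven by $\omega^*\cup\xi'$. Cut each slot at the games of $\omega^*$ which involve a vertex of the current store, and call the resulting intervals \emph{gaps}. In each gap, we ask that $\xi'$ consist exactly of a bounded sequence of games, supplied by Lemma \ref{trees}, with the following effects.
\begin{itemize}
\item If a leaf has just been added, the enlarged store is first stocked.
\item Suppose that the gap ends at time $t$ with a game between $z$ in the store and a vertex outside it, or with the deletion of the leaf $z$. Then $z$ is given type $\chi(z,t-)$, or any type if this is undefined, and the leaves other than $z$ are left with all three types.
\item If the gap ends with a game between two vertices of the store, then the store is prepared as in Lemma \ref{trees}(b).
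\end{itemize}
These instructions keep the store stocked, so they can be followed in every gap in turn.

Suppose that they are all followed. We claim that $\eta'_t(z)=\chi(z,t)$ for every $(z,t)\in P$ with $z$ outside the current store. This follows by induction over the games and the changes of store. The games of $\xi'$ and the exceptional jumps of $\chi$ affect only the store. A vertex of the store has the type given by $\chi$ whenever it leaves the store at a point of $P$, and whenever it plays an outside vertex at a point of $P$. When the store is abandoned at time $(\ell+b)\tau$, its vertices have left $P$ for good, by Lemma \ref{geometry}(iv).

Now take $q=M^2-1$, so that $I_q=[(N-b)\tau,N\tau]$. By Lemma \ref{geometry}(i) and (ii), $g(x_N,\cdot)$ climbs from $0$ to $m$ during $I_q$, in steps of size $1$. Since $h\le m-2$, the vertex $x_N$ takes the types $m-2$, $m-1$ and $m$ modulo $3$ in the process $\eta'$. We have $x_N\in B_q$, and $\xi'$ has no games during $I_q$. So $\eta'$ satisfies $\mathcal R_q$, by Lemma \ref{geometry}(v).

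It remains to estimate the probability of following the instructions. Given $\omega^*$ and the earlier part of $\xi'$, a gap $J$ receives the required games and no others with probability at least $|J|^C$. So, given $\omega^*$, all gaps succeed with probability at least $e^{-CY}$, where
\[Y=\sum_J\log(1/|J|).\]
The gaps depend only on $\omega$, because $\xi$ never involves the current store. Within a slot, the cuts form a Poisson process of rate at most $12\Delta$. Each gap starts at the beginning of the slot or at a cut, and lasts for the minimum of an exponential time and the rest of the slot. As $\log(1/t)$ is integrable at $0$, each slot contributes at most $C$ to $\ee Y$. By Markov's inequality, $Y\le C\ell\tau$ with probability at least $9/10$, independently of $\mathcal H$.

Altogether $\eta'$ satisfies $\mathcal R_q$ with probability at least $\frac3{10}\pr(\mathcal H)e^{-C\ell\tau}$. Applying \eqref{sprinkle} to $U\cup U'$, we obtain $\pr(\mathcal R_q)\ge e^{-C\ell\tau}$ for the original process. This is the required bound, since $\ell=Mb$ and $q=M^2-1$.
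\end{proof}

\begin{proof}[Proof of Proposition \ref{relay}]
By Proposition \ref{crude}, $S(0)$ is stocked at time $1$ with probability at least $c$. Apply Lemma \ref{dichotomy} from that time. As there are at most $M^2$ values of $q$, there is a fixed $q$ such that $B'_q$ contains all three types at time $1+qb\tau$ with probability at least $cM^{-2}\exp(-Cqb\tau/M)$.

Put $i=qbk$, so that $y_i$ is the centre of $B'_q$ and $ir\ge qb\tau$. The remaining time is
\[t'=(1+\eps)ir-1-qb\tau=\eps ir+\frac{ir}{2k}-1.\]
Since $\eps(M-1)\ge5v$, we have $4vb\tau\le t'\le2\eps ir$. In particular $B'_q\subset B(y_i,3vt')$, so Proposition \ref{crude} makes $y_i$ mixed at time $(1+\eps)ir$ with conditional probability at least $e^{-C\eps ir}$. Finally $1/M\le\eps$, and the factor $cM^{-2}$ is absorbed when $r$ is large.
\end{proof}

\subsection{From straight chains to co-existence}

A shortest path need not give straight chains, since $\rho$ may differ greatly from a path metric. However, an optimal chain is mostly straight at some scale. The argument is a simple case of coarse differentiation, in the sense of Eskin, Fisher and Whyte \cite{EFW}. Given $K$ and an $r$-chain $y_0,\ldots,y_L$, call $i\in\{0,\ldots,L-1\}$ \emph{good} if $i+K\le L$ and $y_i,\ldots,y_{i+K}$ is straight. Otherwise call $i$ \emph{bad}.

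\begin{lemma}\label{straight}
Given $\eps\in(0,1)$, $K$, $r_0$ and $\Delta$, there is an integer $d_0$ with the following property. If $d=d(y,x)\ge d_0$, then for some integer $r\ge r_0$ there is an $r$-chain $y=y_0,\ldots,y_L=x$ with $Lr\le2d$ and at most $\eps L$ bad indices.
\end{lemma}

\begin{proof}
For an integer $1\le r\le d$, let $L(r)$ be the least number of steps in an $r$-chain from $y$ to $x$, and put $\phi(r)=rL(r)$. By \eqref{rho},
\[d/(2v)\le\phi(r)\le2d.\]
Choose integers $\Lambda>K$ and $J$ such that
\[\frac{1-\eps/(2K)}{1-K/\Lambda}\le1-\frac\eps{3K},\qquad\Bigl(1-\frac\eps{4K}\Bigr)^J<\frac1{4v}.\]

Let $r=\Lambda^jr_0$ with $0\le j<J$, and suppose that an $r$-chain with $L=L(r)$ steps has more than $\eps L$ bad indices. If $d_0$ is large, at least $\eps L/2$ of them satisfy $i+K\le L$, and at least $\eps L/(2K)$ of those are congruent modulo $K$. For each of the latter, delete $y_{i+1},\ldots,y_{i+K-1}$. Each step of the remaining sequence has $\rho$-length at most $Kr$, and the total is at most $(1-\eps/(2K))\phi(r)$.

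Group consecutive steps greedily into blocks of total length at most $\Lambda r$. Every block but the last has total length more than $(\Lambda-K)r$, and the endpoints of the blocks form a $\Lambda r$-chain. Hence, if $d_0$ is large,
\[\phi(\Lambda r)\le\Lambda r+\Bigl(1-\frac\eps{3K}\Bigr)\phi(r)\le\Bigl(1-\frac\eps{4K}\Bigr)\phi(r).\]
By the bounds on $\phi$, this cannot happen for all $J$ values of $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{subexp}]
It is enough to prove a lower bound $e^{-C\eps t}$ for $\eps\in(0,1)$. Take $K$ and $r_0$ from Proposition \ref{relay}, and $d_0$ from Lemma \ref{straight}. Suppose that $d(y,x)\ge d_0$, and take the chain given by that lemma. Let $f(i)$ be the number of bad indices which are at least $i$.

From any configuration in which $y_i$ is mixed, the probability that $x$ is mixed after time $(1+\eps)(L-i)r$ is at least
\[\exp\bigl(-Cr(\eps(L-i)+f(i))\bigr).\]
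This follows by downward induction on $i$ and the Markov property. At a good index we use Proposition \ref{relay}. At a bad index we move to $y_{i+1}$ by Proposition \ref{crude}, which applies because $d(y_i,y_{i+1})+12\le3vr$.

Thus there is a deterministic time $t(y,x)\in(0,4d(y,x)]$ such that, whenever $y$ is mixed, $x$ is mixed after time $t(y,x)$ with probability at least $e^{-C\eps t(y,x)}$. Call this a trip from $y$ to $x$.

Now let $y$ be mixed, with $d(y,x)\le t/5$. If $d(y,x)\ge d_0$, make a trip to $x$, which takes time at most $4t/5$. If not, make $x$ mixed at time $d_0$ by Proposition \ref{crude}. Since $|V|$ is large, there is a vertex at distance exactly $d_0$ from $x$. Make return trips to it until the time remaining lies in $[1,8d_0+1]$, and finish with Proposition \ref{crude}. All of this succeeds with probability at least $e^{-C\eps t-Cd_0}$, which suffices for large $t$.
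\end{proof}

To use Proposition \ref{subexp} in many places at once, we need a local version. This also allows us to perturb the rates.

\begin{lemma}\label{local}
Let $\eps>0$, and let $j$ be a sufficiently large integer. There are $R$ and $\delta>0$, depending only on $\eps$, $j$ and $\Delta$, such that the following holds if $|V|\ge1/\delta$ and the rates lie in $[1-\delta,1]$. For each vertex $x$ there is an event $\mathcal A(x)$ on which $x$ is mixed at time $5j$, and which is determined by $\eta_0$ and the marked games during $[0,5j]$ on edges meeting $B(x,R)$. If some vertex of $B(x,j)$ is mixed at time $0$, then $\pr(\mathcal A(x))\ge e^{-\eps j}$.
\end{lemma}

\begin{proof}
Let $\mathcal A(x)$ be the event that $x$ is mixed at time $5j$ and no route during $[0,5j]$ goes from outside $B(x,R)$ to $B(x,12)$. This has the required dependence. With equal rates, Proposition \ref{subexp} shows that the first condition has probability at least $3e^{-\eps j}$ when $j$ is large. By \eqref{speed}, we may choose $R$ so that the second fails with probability at most $e^{-\eps j}$. Now choose $\delta$ so small that, with probability at least $1-e^{-\eps j}$, none of the games on which $\mathcal A(x)$ depends has a mark above $1-\delta$. In that case $\mathcal A(x)$ is unaffected by the change of rates.
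\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{local} with $\eps=\frac12\log(1+\alpha)$, taking $j$ so large that $p=e^{-\eps j}\le1/4$. We observe the process in steps of length $5j$. The constants $c_1,c_2,c_3$ below depend only on $\Delta$ and $\alpha$, and we may assume that $s\ge1$ and $n$ is large.

Suppose that at least $u\ge1$ vertices of $H$ are mixed at the start of a step. Let $W$ be the set of vertices of $H$ within distance $j$ of a mixed vertex. Then $|W|\ge u$, and expansion gives $|W|\ge\min\{(1+\alpha)^ju,n/2\}$. The number of $x\in W$ for which $\mathcal A(x)$ occurs has mean at least $p|W|$. It depends on the games on $O(|W|)$ edges, and the games on one edge can change it by only a bounded amount. By the bounded differences inequality \cite{mcdiarmid}, with probability at least $1-e^{-c_1u}$ the number of mixed vertices of $H$ at the end of the step is at least
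\[p|W|/2\ge\min\{2u,pn/4\}.\]

Put $s'=\min\{s,pn/4\}$, so that $s'\ge\max\{1,ps/4\}$. The number of mixed vertices reaches $pn/4$ within $\lceil\log_2n\rceil$ steps with probability at least
\[\prod_{i\ge0}\bigl(1-e^{-c_12^is'}\bigr)\ge1-e^{-c_2s}.\]

A step which starts with at least $pn/4$ mixed vertices also ends with at least $pn/4$, except with probability exponentially small in $n$. At the start of such a step each type occupies at least $pn/(4\Delta^{13})$ vertices. Each of these plays no game during the step with probability at least $e^{-5j\Delta}$. By the bounded differences inequality again, if $\kappa$ is small then each type keeps at least $\kappa n$ vertices throughout the step, except with probability exponentially small in $n$.

For small $\kappa$, a union bound shows that all of the next $e^{\kappa n}$ steps succeed with probability at least $1-e^{-c_3n}$. Finally, if $\kappa$ is small then $(1-e^{-c_2s})(1-e^{-c_3n})\ge1-e^{-\kappa s}$ for all $1\le s\le n$.
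\end{proof}

\subsection{Networks without small separators}

Theorem \ref{main} only asks for an expander as a subgraph, so it applies to any network in our class which cannot be cut cheaply into two large parts.

\begin{theorem}
Suppose that $G$ has $n$ vertices, and that every set of between $n/3$ and $2n/3$ vertices has at least $\alpha n$ neighbours outside itself. Let the initial types be independent and uniform. There is $\kappa>0$, depending only on $\Delta$ and $\alpha$, such that the following holds if $n\ge1/\kappa$ and the rates lie in $[1-\kappa,1]$. With probability at least $1-e^{-\kappa n}$, each type occupies at least $\kappa n$ vertices at every time $t\in[\kappa^{-1}\log n,\,e^{\kappa n}]$.
\end{theorem}

\begin{proof}
We use a standard deletion argument; see \cite{krivelevich}. While the current graph is not an $\alpha$-expander, delete a set of vertices which witnesses this. Suppose that the number of deleted vertices reaches $n/3$. At the first such moment it is at most $2n/3$, and the deleted set has fewer than $2\alpha n/3$ neighbours outside itself in $G$. This contradicts the hypothesis, so $G$ contains an $\alpha$-expander $H$ with at least $2n/3$ vertices.

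Each vertex is initially mixed with probability at least $2/9$. By the bounded differences inequality, at least $n/9$ vertices of $H$ are mixed, except with exponentially small probability. Now apply Theorem \ref{main}.
\end{proof}

\section{Infinite graphs}

On an infinite graph the types can co-exist forever. Recall that $G$ is \emph{non-amenable} if, for some $\alpha>0$, every finite set $A$ has at least $\alpha|A|$ neighbours outside $A$. A vertex-transitive graph has \emph{exponential growth} if $\limsup_{J\to\infty}|B(o,J)|^{1/J}>1$. The first class includes the regular trees of degree at least $3$. The second includes some amenable graphs, such as Cayley graphs of lamplighter groups.

\begin{theorem}\label{infinite}
Let $G$ be infinite, and either non-amenable or vertex-transitive with exponential growth. There is $\kappa>0$ such that the following holds when the rates lie in $[1-\kappa,1]$. From any configuration containing all three types, for every vertex $x$ and type $a$,
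\[\liminf_{t\to\infty}\pr(x\text{ is mixed and has type $a$ at time }t)>0.\]
In particular, with positive probability no type ever dies out. Furthermore, there is a stationary distribution under which each type almost surely occupies infinitely many vertices.
\end{theorem}

\begin{proof}
We use a second moment argument over random paths, a method which goes back to Kesten (see \cite{CD}, and also \cite{BPP}). Fix a vertex $o$, and take $\theta$ and $A$ from Lemma \ref{paths} below. Apply Lemma \ref{local} with $\eps=\theta/3$, put $p=e^{-\eps j}$, and let $\kappa=\min\{\delta,1/2\}$. Let $\mathcal A_i(x)$ be the event $\mathcal A(x)$ for the $i$th step of length $5j$, and let $\mathcal F_i$ be the history up to time $5ji$.

Suppose for now that $o$ is mixed at time $0$. For $l\ge1$, let $\gamma$ be the random walk of length $lj$ given by Lemma \ref{paths}, independent of the process. Put $z_i=\gamma_{j\min\{i,2l-i\}}$ for $0\le i\le2l$. This sequence goes out from $o$ and returns to it, in steps of length at most $j$. Define
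\[W(\gamma)=\prod_{i=1}^{2l}\frac{\mathbf 1_{\mathcal A_i(z_i)}}{\pr(\mathcal A_i(z_i)\mid\mathcal F_{i-1})},\]
where $\gamma$ is held fixed in the denominators, and the product is $0$ as soon as one of the events fails. Up to that point each denominator is at least $p$, and so $\ee W(\gamma)=1$ for each fixed $\gamma$. Let $Z$ be the average of $W(\gamma)$ over $\gamma$. Then $\ee Z=1$, and $Z>0$ implies that $o$ is mixed at time $10jl$.

Consider two walks $\gamma$ and $\gamma'$. If $d(z_i,z'_i)>2R+1$, the $i$th factors of their weights are conditionally independent given $\mathcal F_{i-1}$. Otherwise the product of these factors has conditional mean at most $1/p$. Hence
\[\ee\bigl(W(\gamma)W(\gamma')\bigr)\le p^{-2I-1},\]
where $I$ is the largest $i\le l$ with $d(\gamma_{ij},\gamma'_{ij})\le2R+1$. For independent walks, $\pr(I=i)\le A\Delta^{2R+2}e^{-\theta ij}$. Therefore
\[\ee Z^2\le A\Delta^{2R+2}p^{-1}\sum_{i\ge0}e^{-\theta ij/3},\]
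which is finite and does not depend on $l$. By Cauchy--Schwarz, the probability that $o$ is mixed at time $10jl$ is bounded away from $0$.

From a general configuration containing all three types, Proposition \ref{crude} makes $o$ mixed at some fixed time with positive probability. A second application stocks a store containing $x$ at any prescribed time in a suitable interval of length $10j$ after a return to $o$. Lemma \ref{trees}(a) then gives $x$ type $a$ in one more unit of time, at a further constant cost. This proves the first assertion.

The process is Feller on a compact space, so any weak limit point $\mu$ of the time averages of its law is stationary \cite[Proposition I.1.8]{liggett}. Under $\mu$, the vertex $o$ is mixed with positive probability. Let $\Omega$ be the set of configurations containing all three types, so that $\mu(\Omega)>0$. A missing type never reappears, so $\{\eta_t\in\Omega\}\subset\{\eta_0\in\Omega\}$. In the stationary process these events have the same probability, and hence agree almost surely. Thus $\mu(\,\cdot\mid\Omega)$ is stationary, and from it the process almost surely never leaves $\Omega$.

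Finally, consider a configuration in $\Omega$ in which some type, say $0$, occupies finitely many vertices. Take a finite connected set containing these and a vertex of type $1$. Within this set, play games between types $0$ and $2$ for as long as possible, and then between types $1$ and $0$ for as long as possible. This removes type $0$, so the process leaves $\Omega$ with positive probability. Such configurations therefore have measure zero under $\mu(\,\cdot\mid\Omega)$.
\end{proof}

It remains to supply the random walks. The lemma is essentially known; for the transitive case compare Lyons \cite{lyons}.

\begin{lemma}\label{paths}
Let $G$ be as in Theorem \ref{infinite}, and let $o$ be a vertex. There are $\theta>0$ and $A<\infty$ such that, for every $n$, there is a probability distribution on walks $o=\gamma_0,\ldots,\gamma_n$ in $G$ with $\pr(\gamma_i=z)\le Ae^{-\theta i}$ for all $i\le n$ and all $z\in V$.
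\end{lemma}

\begin{proof}
On a non-amenable graph of bounded degree, simple random walk has spectral radius less than $1$ \cite[Section 6.2]{LP}, and so it has the required property.

In the transitive case, there is $\theta>0$ such that the sphere of radius $J$ about $o$ has at least $e^{2\theta J}$ vertices for arbitrarily large $J$. Fix a shortest path from $o$ to each vertex of such a sphere, and choose one of these paths uniformly. Let $\pi(z)$ be the probability that it visits $z$, and choose $z$ to maximise $\pi(z)e^{\theta d(o,z)}$.

Put $D=J-d(o,z)$. The maximum is at least $1$, while $\pi(z)\le\Delta^De^{-2\theta J}$. So $\Delta^D\ge e^{\theta J}$, and $D\ge n$ if $J$ is large. Condition the path to visit $z$. By the choice of $z$, the probability that it is at a given vertex $z'$ after $i$ further steps is at most $\pi(z')/\pi(z)\le e^{-\theta i}$. An automorphism taking $z$ to $o$ now gives the required distribution.
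\end{proof}

\end{document}
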